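\documentclass[a4paper,reqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\LG}{{}^LG}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GE}{\mathrm{GE}_6}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Trans}{\mathrm{Trans}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
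\newcommand{\der}{\mathrm{der}}
\newcommand{\SC}{\mathrm{sc}}
\newcommand{\sss}{\mathrm{ss}}

\title{A Characterization of the Local Langlands Correspondence by Twisted Endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The local Langlands conjecture predicts a map from the irreducible representations of a reductive $p$-adic group to $L$-parameters, together with a list of properties of this map. For $\GL_n$ the map exists \cite{HT,Hen00}, and the $L$- and $\epsilon$-factors of pairs single it out \cite{Hen93}. For a general group it has been an open problem whether the expected properties determine the map; see \cite{Har} and \cite[\S1.2]{CF}.

Several partial answers are known. For classical groups the correspondence is described by twisted endoscopic transfer to $\GL_n$ \cite{Art,Mok}. This leaves an outer automorphism undetermined for even orthogonal groups and a character twist undetermined for similitude groups \cite{Xu18}, and it does not reach the exceptional groups. For large $p$, regular supercuspidal packets are characterized by a character formula \cite[\S4.4]{FKS}. For tame groups whose Weyl group has order prime to $p$, Cotner and Feng \cite{CF} characterize the restriction of the parameter to inertia, and more in the non-singular case, by base change and descent to twisted Levi subgroups.

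The work closest to ours is that of Bertoloni Meli and Youcis \cite{BMY}, which extends Scholze's characterization for $\GL_n$ \cite{Sch}. They show that the correspondence for supercuspidal parameters is determined by ordinary endoscopy and the Scholze--Shin equations \cite{SS}. They need these equations for every hyperendoscopic group, and they need the parameters of each such group to be determined by their linear representations $r_{-\mu}$. The last condition is restrictive even among classical groups.

In this article we solve the characterization problem for all groups and all parameters when $p$ is odd. Assume the usual compatibilities with tori, parabolic induction, central isogenies and restriction of scalars. Our results are then the following.
\begin{itemize}
\item For $p\geq5$, the twisted endoscopic character identities and the correspondence for $\GL_n$ determine the correspondence for every reductive group, including the internal structure of the packets.
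\item For $p=3$ the same is true once one also prescribes the $27$-dimensional representation attached to parameters of $E_6$. Over $\Q_3$ this condition cannot be dropped.
\item For every $p$, and without any input from $\GL_n$, the parameter is determined after an unramified extension of $p$-power degree. In particular it is determined on inertia.
\item Over $\Q_2$ uniqueness fails, and it cannot be restored by Scholze--Shin equations or by $\gamma$-factors.
\end{itemize}
Like \cite{BMY}, this is a statement about uniqueness: we do not construct the correspondence. On the other hand, only one of the two maps being compared needs to have $L$-packets. The other need only be compatible with transfer, which gives a criterion for the Fargues--Scholze parametrization \cite{FS} to be the correct one.

The use of atomic stability and of induction through endoscopic groups comes from \cite{BMY}. Induction along cyclic base change is classical for $\GL_n$ and appears for other groups in \cite{Har,CF}. The new ingredient is Proposition \ref{rigid}. It says that a parameter which does not come from a smaller group, even after twisting by a character, is determined by its central character and its restrictions to cyclic extensions. The only exception is an unramified twist of order $p$, which can occur only if $p$ divides the order of the center of $\hG_\der$.

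\section{Notation}\label{notation}

Fix a $p$-adic field $F_0$ and an algebraic closure of it. The letters $F,E,K$ denote finite extensions of $F_0$ in this closure, and $I_F\subset W_F$ are the inertia and Weil groups. Reductive groups over these fields are connected and, unless stated otherwise, quasi-split. We write $\LG=\hG\rtimes W_F$. The groups $\hG_\der$, $\hG_\SC$ and $\hG_\ad$ are the derived group of $\hG$, its simply connected cover, and $\hG/Z(\hG)$.

An \emph{$L$-parameter} is a homomorphism $\phi:W_F\times\SL_2(\C)\to\LG$ as in \cite[\S8]{Bor}. We write $\sim$ for $\hG$-conjugacy. We call $\phi$ \emph{discrete} if its centralizer in $\hG$ is finite modulo $Z(\hG)^{W_F}$, \emph{semisimple} if it is trivial on $\SL_2$, and \emph{supercuspidal} if it is both. Put
\[
\phi^\sss(w)=\phi\big(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big).
\]
A parameter which is bounded modulo the center is determined up to conjugacy by $\phi^\sss$. Indeed, the polar decomposition recovers $\phi|_{W_F}$ and the neutral element of the $\mathfrak{sl}_2$-triple, and this element determines the triple up to conjugacy in the centralizer of $\phi(W_F)$.

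Let $\theta$ be an automorphism of $G$ of finite order preserving a pinning. Let $\mathbf a\in H^1(W_F,Z(\hG))$, with associated character $\omega$ of $G(F)$. An irreducible $\pi$ with $\pi\circ\theta\cong\pi\otimes\omega$ has a twisted character, defined up to a scalar, and the twisted characters of distinct $\pi$ are linearly independent. A \emph{virtual (twisted) character} is a finite $\C$-linear combination of (twisted) characters. Its \emph{support} is the set of $\pi$ which occur in it. We call it \emph{discrete} if all these $\pi$ are essentially square-integrable.

We use \emph{endoscopic data} $(H,\cH,s,\xi)$ for $(G,\theta,\mathbf a)$ in the sense of \cite[\S2.1]{KS}. Thus $\cH$ is a split extension of $W_F$ by $\hH$, and $\xi:\cH\to\LG$ is an $L$-embedding. The automorphism $\tau=\mathrm{Int}(s)\circ\widehat\theta$ of $\hG$ is semisimple and commutes with conjugation by $\xi(\cH)$, and $\xi(\hH)=(\hG^\tau)^\circ$. The datum is \emph{elliptic} if $\xi(Z(\hH)^{W_F})^\circ\subset Z(\hG)$.

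Each datum is equipped with a central extension $H_1$ of $H$ by an induced torus $Z_1$, and an $L$-embedding $\xi_1:\cH\to{}^LH_1$ extending $\hH\to\hH_1$. These always exist \cite[\S2.2]{KS}, and they determine a character $\chi_1$ of $Z_1(F)$. Transfer of functions \cite{Ngo,Wal} gives a map $\Trans$ from stable distributions on $H_1(F)$ with $Z_1(F)$-character $\chi_1$ to distributions on $G(F)$. We use the transfer factors of \cite{KS}, corrected as in \cite{KS12}, in the form that matches the chosen normalization of class field theory.

\begin{lem}\label{zlem}
The map $\phi\mapsto\xi_1\circ\phi$ is a bijection from the $\hH$-conjugacy classes of parameters with values in $\cH$ to the classes of parameters of $H_1$ whose image in ${}^LZ_1$ is the parameter of $\chi_1$. The analogous statement holds over any finite extension of $F$.
\end{lem}
\begin{proof}
The group $\xi_1(\cH)$ is the preimage of a section of ${}^LZ_1\to W_F$ representing $\chi_1$. Since $\hH_1\to\widehat Z_1$ is onto, our map is onto. If $g\in\hH_1$ conjugates one parameter in $\xi_1(\cH)$ to another, then its image lies in $\widehat Z_1^{W_F}$. This group is connected, so it is the image of $Z(\hH_1)^{W_F}$. We may therefore modify $g$ so that it lies in $\hH$.
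\end{proof}

Two kinds of elliptic data will be important.
\begin{itemize}
\item[(A)] Let $\phi$ be a supercuspidal parameter of $G$. Let $s\in\hG$ be a non-central element whose image in $\hG_\ad$ is fixed by $\phi(W_F)$. This image has finite order, and $s\phi(w)s^{-1}=a(w)\phi(w)$ for a cocycle $a$ with values in $Z(\hG)$. Then $\hH=Z_{\hG}(s)^\circ$ and $\cH=\hH\cdot\phi(W_F)$ define an endoscopic datum for $(G,1,[a])$. It is elliptic, and $\xi_1\circ\phi$ is supercuspidal, because $\phi(W_F)$ fixes no nonzero vector in $\Lie(\hG_\der)$.
\item[(B)] Let $E/F$ be cyclic, and let $\theta$ be the automorphism of $\Res_{E/F}G_E$ given by a generator of the Galois group. The diagonal embedding makes $G=H=H_1$ an elliptic endoscopic group of $(\Res_{E/F}G_E,\theta,1)$. Under Shapiro's lemma, $\xi\circ\phi$ corresponds to $\phi|_{W_E}$.
\end{itemize}

Finally, $\GE$ is the split group $(E_6^\SC\times\mathbb G_m)/\mu_3$. Its dual group has the same form. We let $r_{27}$ be a $27$-dimensional minuscule representation of the dual group on which the center $\C^\times$ acts faithfully.

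\section{Statement of main result}

A \emph{parametrization} $\lambda$ assigns, for all $F$ and all $G$ over $F$, a class $\lambda(\pi)$ of semisimple parameters to each $\pi\in\Irr(G(F))$, subject to the following conditions.
\begin{itemize}[leftmargin=1.5cm]
\item[\textbf{(Tor)}] For tori, $\lambda$ is given by class field theory.
\item[\textbf{(Ind)}] If $\pi$ is a subquotient of the normalized parabolic induction of $\sigma\in\Irr(M(F))$, then $\lambda(\pi)$ is the composite of $\lambda(\sigma)$ with ${}^LM\to\LG$.
\item[\textbf{(Iso)}] If $f:G'\to G$ induces an isomorphism of adjoint groups and $\pi'$ is a constituent of $\pi\circ f$, then $\lambda(\pi')\sim{}^Lf\circ\lambda(\pi)$.
\item[\textbf{(Res)}] $\lambda$ is compatible with products and, through Shapiro's lemma, with restriction of scalars.
\end{itemize}
Applying these to $Z(G)^\circ\times G\to G$, one sees that the image of $\lambda(\pi)$ in $(\hG/\hG_\der)\rtimes W_F$ is the parameter of the central character of $\pi$ on $Z(G)^\circ(F)$.

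We say that $\lambda$ is \emph{compatible with transfer} if the following holds for every elliptic endoscopic datum of every $(G,\theta,\mathbf a)$.
\begin{itemize}[leftmargin=1.5cm]
\item[\textbf{(Tr)}] Let $\Theta$ be a stable discrete virtual character of $H_1(F)$ with $Z_1(F)$-character $\chi_1$. Using Lemma \ref{zlem}, write $\Theta=\sum_\psi\Theta_\psi$ with $\Theta_\psi$ supported on $\lambda^{-1}(\xi_1\circ\psi)$. Then each $\Theta_\psi$ is stable, and $\Trans(\Theta_\psi)$ is a virtual twisted character supported on $\lambda^{-1}(\xi\circ\psi)$.
\end{itemize}

A \emph{local Langlands correspondence} $\LL$ assigns, for all $F$ and $G$, a class of $L$-parameters to each $\pi\in\Irr(G(F))$. We require that $\LL^\sss:\pi\mapsto\LL(\pi)^\sss$ be a parametrization and that the following hold, where $\Pi_\phi=\LL^{-1}(\phi)$.
\begin{itemize}[leftmargin=1.5cm]
\item[\textbf{(Lan)}] Essentially tempered representations have parameters which are bounded modulo the center. The parameter of a Langlands quotient is that of the inducing representation, composed with ${}^LM\to\LG$.
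\item[\textbf{(Disc)}] $\pi$ is essentially square-integrable if and only if $\LL(\pi)$ is discrete. For discrete $\phi$ the set $\Pi_\phi$ is finite and non-empty. It contains a non-supercuspidal representation if $\phi$ is non-trivial on $\SL_2$.
\item[\textbf{(St)}] For discrete $\phi$ there is a stable virtual character $S\Theta_\phi$ with support exactly $\Pi_\phi$. These span the stable discrete virtual characters.
\item[\textbf{(ECI)}] For every elliptic endoscopic datum, and every parameter $\phi$ with values in $\cH$ such that $\xi_1\circ\phi$ is discrete, $\Trans(S\Theta_{\xi_1\circ\phi})$ is a nonzero virtual twisted character supported on $\Pi_{\xi\circ\phi}$.
\end{itemize}
These are weak forms of standard conjectures; see \S\ref{axioms}. By \textbf{(St)} and \textbf{(ECI)}, the parametrization $\LL^\sss$ is compatible with transfer. By \textbf{(Lan)}, it determines $\LL$.

\begin{thm}\label{main}
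Let $\LL$ be a local Langlands correspondence and put $\lambda=\LL^\sss$. Let $\lambda'$ be any parametrization compatible with transfer.
\begin{enumerate}
\item For every $G$ and every $\pi\in\Irr(G(F))$ there is an unramified extension $F'/F$ of $p$-power degree such that $\lambda'(\pi)|_{W_{F'}}\sim\lambda(\pi)|_{W_{F'}}$.
\item If $p$ does not divide the order of the absolute Weyl group of $G$, then $\lambda'=\lambda$ on $G$.
\item Suppose that $p$ is odd and that $\lambda'=\lambda$ on $\GL_n(F)$ for all $n$ and $F$. If $p=3$, suppose also that $r_{27}\circ\lambda'(\pi)\cong r_{27}\circ\lambda(\pi)$ for all $F$ and all supercuspidal $\pi$ of $\GE(F)$. Then $\lambda'=\lambda$ on all groups.
\end{enumerate}
\end{thm}

A \emph{refinement} of $\LL$ consists of the data of \cite[Conjecture G]{Kal16}. For each bounded $\phi$, each Whittaker datum and each rigid inner twist $(G',z)$ of $G$, these are a packet $\Pi_\phi(G',z)$ and a bijection $\iota$ from it to the irreducible representations of $\pi_0(S_\phi^+)$ with the central character given by $z$. We require that the packet on the trivial twist be $\Pi_\phi$, that $S\Theta_\phi=\sum_\pi\dim\iota(\pi)\,\Theta_\pi$, and that the ordinary endoscopic character identities hold exactly.

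\begin{cor}\label{unique}
If $p\geq5$, there is at most one local Langlands correspondence which agrees with that of Harris--Taylor and Henniart for general linear groups. If $p=3$, there is at most one for which, in addition, $r_{27}\circ\LL^\sss$ is prescribed on the supercuspidal representations of $\GE$. For any $p$, a correspondence has at most one refinement.
\end{cor}

The restrictions on $p$ are necessary.

\begin{thm}\label{sharp}
Let $F_0=\Q_p$ with $p\in\{2,3\}$, and let $\LL$ be a local Langlands correspondence. There is a second one, $\LL'$, which agrees with $\LL$ on all general linear groups but differs from it on $\mathrm{GSp}_{16}(\Q_2)$, respectively on $\GE(\Q_3)$. If $\LL$ has a refinement, so does $\LL'$. For $p=2$, the elements $\LL'(\pi)^\sss(w)$ and $\LL(\pi)^\sss(w)$ are $\hG$-conjugate for all $G$, $\pi$ and $w$.
\end{thm}

\section{Rigidity of primitive parameters}

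Let $\phi$ be a supercuspidal parameter of $G$. Let $\Gamma\supset I\supset P$ be the images in $\Aut(\hG)$ of $W_F$, of inertia and of wild inertia, acting by conjugation through $\phi$. The group $\Gamma$ is finite. Indeed, $I$ is finite, a power of Frobenius acts as conjugation by an element of the centralizer of $\phi$, and a power of that element is central. Thus $\Gamma$ is solvable, $P$ is a $p$-group, $I/P$ is cyclic of order prime to $p$, and $\Gamma/I$ is cyclic.

We call $\phi$ \emph{primitive} if $\hG_\ad^\Gamma=1$. So a supercuspidal parameter is either primitive or factors through a datum of type (A).

\begin{lem}\label{euler}
Let $\ell$ be a prime. Suppose that a finite $\ell$-group $L$ acts on a possibly disconnected complex reductive group $C$, with $C^L=1$. Then $C$ is finite.
\end{lem}
\begin{proof}
The Euler characteristics satisfy $\chi(C)\equiv\chi(C^L)=1\pmod\ell$. If $C$ were infinite, it would contain a non-trivial torus. This torus acts freely by translation, so $\chi(C)$ would be $0$.
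\end{proof}

\begin{lem}\label{center}
Let a finite solvable group $N$ act on a connected complex reductive group $C$. If $x\in Z(C)^N$ has finite order prime to $|N|$, then $x\in(C^N)^\circ$.
\end{lem}
\begin{proof}
We argue by induction on $|N|$. Let $N'$ be a normal subgroup of prime index $m$. By induction $x$ lies in the connected reductive group $C'=(C^{N'})^\circ$, and it is central there. A generator $\sigma$ of $N/N'$ preserves a maximal torus $T$ of $C'$ \cite[Theorem 7.5]{Ste}, and $x\in T$. The norm $t\mapsto t\sigma(t)\cdots\sigma^{m-1}(t)$ maps $T$ into $(T^\sigma)^\circ$ and sends $x$ to $x^m$. As $m$ is prime to the order of $x$, we get $x\in(T^\sigma)^\circ\subset(C^N)^\circ$.
\end{proof}

\begin{prop}\label{rigid}
Suppose that $G$ is not a torus. Let $\phi$ be primitive, and let $\psi$ be a semisimple parameter such that
\begin{enumerate}[label=(\alph*)]
\item $\phi$ and $\psi$ have conjugate images in $(\hG/\hG_\der)\rtimes W_F$;
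\item $\psi|_{W_E}\sim\phi|_{W_E}$ whenever $W_E$ is the preimage of a normal subgroup of prime index in $\Gamma$.
\end{enumerate}
Suppose that $\psi\not\sim\phi$. Then $\Gamma^\ab$ is a $p$-group, and $p$ divides both $|Z(\hG_\der)|$ and $[\Gamma:I]$. Moreover $\psi\sim z\phi$, where $z\in H^1(W_F,Z(\hG))$ has order $p$ and is inflated from the unramified extension of degree $p$.
\end{prop}
\begin{proof}
Put $Z=Z(\hG)$. As $\hG_\ad\neq1$, the solvable group $\Gamma$ is non-trivial, so it has normal subgroups of prime index.

\emph{Step 1.} Let $\Gamma'$ be such a subgroup, let $W_E$ be its preimage, and let $\sigma$ generate $\Gamma/\Gamma'$. After conjugation we may assume that $\psi=\phi$ on $W_E$. Then $b(w)=\psi(w)\phi(w)^{-1}$ centralizes $\phi(W_E)$, and $b$ is a cocycle of $\Gamma/\Gamma'$ with values in $S=\hG^{\Gamma'}$.

By Lemma \ref{euler} the group $\hG_\ad^{\Gamma'}$ is finite, and hence so is the image $\overline S$ of $S$ in it. Since $\sigma$ fixes only the identity of $\overline S$, the map $x\mapsto x^{-1}\sigma(x)$ is injective on $\overline S$, and therefore bijective. After conjugating $\psi$ by an element of $S$ we thus have $b(\sigma)\in Z$. So $\psi\sim z\phi$ with $z$ inflated from $H^1(\Gamma/\Gamma',Z^{\Gamma'})$.

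\emph{Step 2.} Let $z,z'$ be cocycles with values in $Z$. If $g$ conjugates $z\phi$ to $z'\phi$, then its image lies in $\hG_\ad^\Gamma=1$, so $z$ and $z'$ are cohomologous. Hence the class $z\in H^1(\Gamma,Z)\subset H^1(W_F,Z)$ of Step 1 does not depend on $\Gamma'$. It is non-trivial, and it is killed by every prime dividing $|\Gamma^\ab|$. Therefore $\Gamma^\ab$ is an $\ell$-group for a single prime $\ell$, and $z$ has order $\ell$.

By (a) and the injectivity of inflation, $z$ dies in $H^1(\Gamma,\hG/\hG_\der)$. As $\hG/\hG_\der=Z/Z(\hG_\der)$, it comes from $H^1(\Gamma,Z(\hG_\der))$. Writing $A$ for the $\ell$-primary part of $Z(\hG_\der)$, we conclude that
\begin{equation}\label{nonzero}
H^1(\Gamma,A)\neq0 .
\end{equation}

\emph{Step 3.} We show that $\ell=p$. Suppose not, and let $N\subset I$ be the preimage of the prime-to-$\ell$ part of $I/P$. Then $N$ is normal in $\Gamma$ and has order prime to $\ell$. The cyclic group $\Gamma/I$ is an $\ell$-group, so $\Gamma/N$ is an $\ell$-group as well. By Lemma \ref{euler} the group $\hG_\ad^N$ is finite, so $(\hG_\der^N)^\circ=1$. Lemma \ref{center} now gives $A^N=1$. Thus $H^1(\Gamma,A)=H^1(\Gamma/N,A^N)=0$, contradicting \eqref{nonzero}.

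\emph{Step 4.} So $\Gamma^\ab$ is a $p$-group, and $p$ divides $|Z(\hG_\der)|$ by \eqref{nonzero}. If $\Gamma=I$, then $I/P$ is a quotient of $\Gamma^\ab$ and so is trivial. Then $\Gamma=P$, which contradicts Lemma \ref{euler} for $C=\hG_\ad$. Hence $\Gamma/I$ is a non-trivial $p$-group, and in Step 1 we may take $E$ unramified of degree $p$.
\end{proof}

For $p=3$ the remaining twist is visible in $r_{27}$.

\begin{lem}\label{e6}
Let $p=3$, and let $\phi$ be a primitive parameter of $\GE$ such that $\Gamma^\ab$ is a $3$-group. Put $V=r_{27}\circ\phi$, and let $u$ be an unramified character of order $3$. Then $V\not\cong V\otimes u$.
\end{lem}
\begin{proof}
Here $\Gamma\subset\hG_\ad$. An isomorphism $V\to V\otimes u$ commutes with $\phi(I_F)$. By Schur's lemma, we are done if $V$ is irreducible under $I_F$.

The $3$-group $\Gamma/I$ acts non-trivially on each quotient of $I/P$ of prime order, since $\Gamma^\ab$ is a $3$-group. So every prime dividing $|I/P|$ is $1$ modulo $3$. Also $P\neq1$. Otherwise $I$ would be cyclic and $\hG_\ad^I$ infinite, contrary to Lemma \ref{euler}.

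Let $B\subset Z(P)$ be a minimal normal subgroup of $\Gamma$. It is an irreducible $\mathbb F_3[\Gamma]$-module with $B^\Gamma=1$, and hence $B^I=1$. So $I$ acts on $B$ through a cyclic group of order $e>1$. Each subgroup of this cyclic group is normalized by $\Gamma$. By irreducibility the cyclic group therefore acts freely on the non-trivial elements of $B$ and of its dual. Thus $e$ divides $|B|-1$, and so $|B|\notin\{3,9,81\}$.

Let $\widetilde B$ be the preimage of $B$ in $\hG_\der$, an extension of $B$ by $\mu_3$. Commutators give a $\Gamma$-equivariant homomorphism $P\to\Hom(B,\mu_3)$. There are three cases.

If $\widetilde B$ is not abelian, it is extraspecial, with $|B|=3^{2k}$ and $3^k$ dividing $27$. Then $k=3$, and $V$ is irreducible under $I_F$.

Suppose that $\widetilde B$ is abelian and that $P\to\Hom(B,\mu_3)$ is non-trivial. This map is then onto. So $P$ permutes transitively the $|B|$ characters of $\widetilde B$ which extend the action of $\mu_3$ on $V$. Hence $|B|=27$, and again $V$ is irreducible under $I_F$.

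Finally suppose that $P$ centralizes $\widetilde B$. By coprime action $\widetilde B=B'\times\mu_3$, where $B'=[\widetilde B,I]\cong B$ is $\Gamma$-stable. We have $\dim V^{B'}=27-ke$ with $k\geq1$. An isomorphism $V\cong V\otimes u$ commutes with $B'$, so it gives $V^{B'}\cong V^{B'}\otimes u$. Taking determinants, $3$ divides $\dim V^{B'}$. Then $3\mid k$, so $e=7$ and $B$ has rank at least $6$. Thus $\widetilde B$ is elementary abelian of rank at least $7$. This is impossible, as the simply connected group of type $E_6$ has $3$-rank $6$ \cite{Gri}.
\end{proof}

\section{Proof of main result}

Let $\LL$, $\lambda$ and $\lambda'$ be as in Theorem \ref{main}. Write $\phi\approx\psi$ if $\phi$ and $\psi$ become conjugate over an unramified extension of $p$-power degree. The symbol $\equiv$ stands for either $\sim$ or $\approx$. We say that $\pi$ \emph{fails} for $\equiv$ if $\lambda'(\pi)\not\equiv\lambda(\pi)$.

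A group, over any of our fields, is \emph{smaller} than $G$ if the root system of its dual is isomorphic to a proper subsystem of that of $\hG$. Proper Levi subgroups of $G$ are smaller than $G$, and so are the groups $H_1$ in (A).

\begin{lem}\label{constant}
If $\phi$ is discrete, then $\lambda'$ is constant on $\Pi_\phi$.
\end{lem}
\begin{proof}
Apply \textbf{(Tr)} to the trivial endoscopic datum. It shows that the part of $S\Theta_\phi$ supported on any fiber of $\lambda'$ is stable. By \textbf{(St)} this part is a multiple of $S\Theta_\phi$.
\end{proof}

\begin{lem}\label{primitive}
Suppose that no representation of a group smaller than $G$ fails for $\equiv$. If $\pi\in\Irr(G(F))$ fails for $\equiv$, then $\pi$ is supercuspidal and $\LL(\pi)$ is primitive.
\end{lem}
\begin{proof}
By \textbf{(Ind)}, only supercuspidal representations of $G(F)$ can fail. So $\phi=\LL(\pi)$ is discrete. By Lemma \ref{constant} every member of $\Pi_\phi$ fails. All of them are therefore supercuspidal, and $\phi$ is supercuspidal by \textbf{(Disc)}.

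Suppose that $\phi$ is not primitive, and choose a datum of type (A) for it. The group $H_1$ is smaller than $G$. By Lemmas \ref{zlem} and \ref{constant}, the value of $\lambda'$ on $\Pi_{\xi_1\circ\phi}$ is $\xi_1\circ\psi$ for some $\psi:W_F\to\cH$ with $\psi\equiv\phi$ in $\cH$. By \textbf{(ECI)}, $\Trans(S\Theta_{\xi_1\circ\phi})$ is nonzero and supported on $\Pi_\phi$. By \textbf{(Tr)}, it is supported on $\lambda'^{-1}(\xi\circ\psi)$. Hence some member of $\Pi_\phi$ does not fail, which is a contradiction.
\end{proof}

\begin{lem}\label{bc}
Suppose that no representation of a group smaller than $G$ fails for $\equiv$, but that some representation of $G(F)$ does. After replacing $F$ by a finite extension, there is a failing $\pi\in\Irr(G(F))$ with the following property. The parameter $\phi=\lambda(\pi)$ is primitive, and $\psi=\lambda'(\pi)$ satisfies $\psi|_{W_E}\equiv\phi|_{W_E}$ for all $E$ as in Proposition \ref{rigid}(b).
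\end{lem}
\begin{proof}
By Lemma \ref{primitive}, every failing representation of $G$ over a finite extension of $F$ has a primitive parameter. Choose one, $\pi$, for which $|\Gamma|$ is minimal, and rename its field $F$.

Given $E$, transfer $S\Theta_\phi$ along the datum (B), and let $\pi_E\in\Irr(G(E))$ lie in the support of the result. Such a $\pi_E$ exists by \textbf{(ECI)}. By \textbf{(ECI)}, \textbf{(Tr)}, \textbf{(Res)} and Lemma \ref{constant},
\[
\lambda(\pi_E)\sim\phi|_{W_E},\qquad\lambda'(\pi_E)\sim\psi|_{W_E}.
\]
The image of $\phi|_{W_E}$ in $\Aut(\hG)$ is a proper subgroup of $\Gamma$. By minimality, $\pi_E$ does not fail.
\end{proof}

The last lemma allows us to change the center.

\begin{lem}\label{change}
Let $G^0$ be a group over $F$ whose derived group is simply connected and whose center is an induced torus. If $\lambda'=\lambda$ on $G^0$, then $\lambda'=\lambda$ on every $G$ over $F$ with $G_\ad\cong G^0_\ad$.
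\end{lem}
\begin{proof}
Put $G^\sharp=G\times_{G_\ad}G^0$ and $D=G^\sharp/G^\sharp_\der$. The group $G^\sharp_\der$ maps isomorphically onto $G^0_\der$. So $G^\sharp\to G^0\times D$ is an embedding whose image contains the derived group. Every irreducible representation of $G^\sharp(F)$ therefore occurs in the restriction of one of $G^0(F)\times D(F)$ \cite[\S2]{Tad}. By \textbf{(Tor)}, \textbf{(Res)} and \textbf{(Iso)}, we get $\lambda'=\lambda$ on $G^\sharp$.

The map $G^\sharp\to G$ is a central extension by an induced torus, so it is onto on $F$-points. We conclude by \textbf{(Iso)} and Lemma \ref{zlem}.
\end{proof}

Every adjoint group is of the form $G^0_\ad$. To see this, embed the center of its simply connected cover in an induced torus and form the pushout.

\begin{proof}[Proof of Theorem \ref{main}]
In each part we take a counterexample $G$ with the least number of roots. It is not a torus, by \textbf{(Tor)}. Condition (a) of Proposition \ref{rigid} always holds for $\lambda(\pi)$ and $\lambda'(\pi)$, by the compatibility with central characters.

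(1) Take $\phi$ and $\psi$ as in Lemma \ref{bc} for the relation $\approx$. If $p$ divides $[\Gamma:I]$, then the unramified extension of degree $p$ is one of the fields $E$. So $\psi\approx\phi$, a contradiction.

Otherwise, choose an unramified $F'/F$ of $p$-power degree so large that $\psi|_{W_{EF'}}\sim\phi|_{W_{EF'}}$ for each of the finitely many $E$. Since $p\nmid[\Gamma:I]$, the parameter $\phi|_{W_{F'}}$ has the same groups $\Gamma$ and $I$ as $\phi$. Proposition \ref{rigid} applies over $F'$, and its exceptional case is excluded. Thus $\psi|_{W_{F'}}\sim\phi|_{W_{F'}}$, again a contradiction.

(2) The hypothesis on the Weyl group passes to smaller groups. Lemma \ref{bc} for $\sim$ and Proposition \ref{rigid} show that $p$ divides $|Z(\hG_\der)|$. But every prime factor of this number divides the order of the Weyl group.

(3) Write $G_\ad=\prod_i\Res_{K_i/F}G_i$ with the $G_i$ absolutely simple. If $G_\ad$ is not absolutely simple, then each $G_i$ is smaller than $G$. Choose groups $G_i^0$ as in Lemma \ref{change} with adjoint groups $G_i$. By minimality and \textbf{(Res)}, we have $\lambda'=\lambda$ on $\prod_i\Res_{K_i/F}G_i^0$, and hence on $G$. So $G_\ad$ is absolutely simple.

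Enlarge $F$ as in Lemma \ref{bc} for $\sim$. By Proposition \ref{rigid}, $\Gamma^\ab$ is a $p$-group and $p$ divides $|Z(\hG_\der)|$. As $p$ is odd, either $G$ has type $A$, or $p=3$ and $G$ has type $E_6$. In both cases the outer automorphism group of $\hG_\ad$ has order at most $2$. The image of $\Gamma$ in it is trivial, so $G_\ad$ is split.

In type $A$, Lemma \ref{change} with $G^0=\GL_n$ gives a contradiction. In type $E_6$, the same lemma shows that some representation of $\GE(F)$ fails. Apply Lemma \ref{bc} and Proposition \ref{rigid} to $\GE$. We obtain a supercuspidal $\pi$ with $\lambda'(\pi)\sim z\lambda(\pi)$, where $\lambda(\pi)$ is as in Lemma \ref{e6} and $z$ is an unramified character of order $3$. By that lemma $r_{27}\circ\lambda'(\pi)\not\cong r_{27}\circ\lambda(\pi)$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
The first two statements follow from Theorem \ref{main}(3), since $\LL^\sss$ is compatible with transfer and determines $\LL$.

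Consider two refinements of $\LL$. For discrete $\phi$, their stable characters are proportional by \textbf{(St)}. Both have positive integer coefficients, one of which is $1$, so they are equal. A general bounded $\phi$ comes from a discrete parameter $\phi_M$ of a Levi subgroup. The character identity for a generic element of $(Z(\widehat M)^{W_F})^\circ$ expresses $S\Theta_\phi$ as the transfer of $S\Theta_{\phi_M}$. So all the stable characters agree, for all quasi-split groups.

The character identities now determine $\sum_\pi\mathrm{tr}\,\iota(\pi)(\dot s)\,\Theta_\pi$ for every $(G',z)$ and every semisimple $\dot s\in S_\phi^+$. By linear independence of characters, they determine $\Pi_\phi(G',z)$ and $\iota$.
\end{proof}

\section{Examples and Discussion of Assumptions}

\subsection{The axioms}\label{axioms}

The conditions \textbf{(Tor)}, \textbf{(Iso)}, \textbf{(Res)}, \textbf{(Lan)} and \textbf{(Disc)} are among the usual desiderata \cite[\S10]{Bor}, \cite{Har}, and \textbf{(Ind)} is \cite[Conjecture 5.2.2]{Hai}. The spanning assertion in \textbf{(St)} is atomic stability. For supercuspidal packets it is deduced from the ordinary character identities in \cite[Proposition 4.2]{BMY}, by an argument of Hiraga.

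Of the conjectural twisted character identities \cite{Xu16,Kal22}, condition \textbf{(ECI)} retains only the support and the non-vanishing. The non-vanishing reflects the fact that the generic member of the packet has coefficient $1$. The proof of Theorem \ref{main} uses \textbf{(ECI)} and \textbf{(Tr)} only for the trivial datum and the data (A) and (B). The characters $\omega$ in (A) matter: they are what makes the centralizer in $\hG_\ad$, rather than in $\hG$, the relevant one.

The hypotheses of Theorem \ref{main}(3) are of the kind that Scholze--Shin equations provide, since these equations compute the traces of $r_{-\mu}\circ\LL^\sss$. For $\GL_n$ this is the characterization in \cite{Sch}. So for odd $p$ the program of \cite{BMY} can be completed with such equations for $\GL_n$ alone, together with one minuscule cocharacter of $E_6$ when $p=3$.

\subsection{The Fargues--Scholze parametrization}

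After fixing $\overline{\Q}_\ell\cong\C$ and matching normalizations, the map $\lambda^{\mathrm{FS}}$ of \cite{FS} is a parametrization and is the usual one for $\GL_n$ \cite[Theorem I.9.6]{FS}. The stability assertion in \textbf{(Tr)} follows for it from a theorem of Hansen \cite{Han}. Its agreement with the known correspondences has been proved for most classical groups; see \cite{DHKZ} and the references there. For general groups Theorem \ref{main} gives the following criterion, in which \textbf{(Tr)} is a twisted form of Haines's conjecture on transfer and the stable Bernstein center \cite{Hai}.

\begin{cor}
Let $p\geq5$, and let $\LL$ be a local Langlands correspondence which is the usual one for general linear groups. Then $\lambda^{\mathrm{FS}}=\LL^\sss$ on all quasi-split groups if and only if $\lambda^{\mathrm{FS}}$ satisfies \textbf{\emph{(Tr)}} for the trivial datum and the data of types \emph{(A)} and \emph{(B)}.
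\end{cor}

We do not prove that $\lambda^{\mathrm{FS}}$ satisfies this condition.

\subsection{Modifying a correspondence}

The rest of the paper proves Theorem \ref{sharp}. Put $d=17$ if $p=2$, and $d=13$ if $p=3$. The order of $p$ modulo $d$ is $8$, respectively $3$. Let $v:W_{\Q_p}\to\Z$ be the degree. Let $J$ be the closed subgroup of $I_{\Q_p}$ generated by its pro-$d$ subgroups. It is normal in $W_{\Q_p}$ and has no quotient of order $2$. We have:
\begin{equation}\label{cyclic}
\text{if $E/K$ is cyclic, $J\subset W_K$ and $J\not\subset W_E$, then }v(W_K)\subset p\Z .
\end{equation}
Indeed, $d$ then divides the ramification index of the abelian extension $E/K$. So it divides the order of the multiplicative group of the residue field of $K$.

Consider simply connected semisimple complex groups $\sG$ with an action of $J$ through a finite quotient. A \emph{rule} attaches to each simple $\sG$ an element $c(\sG)\in\sG$ with $c(\sG)^p=1$. For general $\sG$ we let $c(\sG)$ be the product of these elements over the $J$-stable simple factors. We require two properties.
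\begin{itemize}
\item[(i)] Let $f:\sG\to\sG'$ be an isomorphism and $w\in W_{\Q_p}$. If $f\circ j=(wjw^{-1})\circ f$ for all $j\in J$, then $f(c(\sG))=c(\sG')$.
\item[(ii)] Let $\sG$ be simple, and let $\tau$ be a semisimple automorphism commuting with $J$. Let $\sH$ be the simply connected cover of the derived group of $(\sG^\tau)^\circ$. Then $\sH\to\sG$ sends $c(\sH)$ to $c(\sG)$.
\end{itemize}
Fix a rule, and let $\phi$ be an $L$-parameter of $G$ over $F$. If $J\subset W_F$, then $J$ acts on $\hG_\SC$ through $\phi$, and we let $c_\phi\in\hG$ be the image of $c(\hG_\SC)$. Otherwise put $c_\phi=1$. By (i), $c_\phi$ commutes with the image of $\phi$ and with the centralizer of $\phi(I_F)$. Define
\[
\alpha(\phi)(w,x)=c_\phi^{\,v(w)}\phi(w,x).
\]

\begin{lem}\label{modify}
If $\LL$ is a local Langlands correspondence, then so is $\alpha\circ\LL$. If the former has a refinement, so does the latter.
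\end{lem}
\begin{proof}
The parameters $\phi$ and $\alpha(\phi)$ agree on $I_F\times\SL_2$. So $c_{\alpha(\phi)}=c_\phi$ and $\alpha^p=1$, and the two parameters have the same centralizer. The map $\alpha$ is trivial for tori and preserves boundedness. By construction it commutes with $\phi\mapsto\phi^\sss$, with the maps in \textbf{(Iso)} and \textbf{(Res)}, and with the embeddings $\xi_1$.

It remains to show that $\xi\circ\alpha(\phi)\sim\alpha(\xi\circ\phi)$ for every endoscopic datum, elliptic or not, and every $\phi$ with values in $\cH$. This includes the Levi embeddings.

The automorphism $\tau$ commutes with the action of $W_F$ on $\hG_\SC$ through $\xi\circ\phi$. We compare $\xi(c_\phi)$ and $c_{\xi\circ\phi}$ on one orbit of simple factors under $W_F$ and $\tau$ at a time. Choose a factor $\sG_1$ in the orbit. Let $W_E$ be its stabilizer, and let $W_K$ be the stabilizer of its $\tau$-orbit, which has $m$ elements, say. Then $E/K$ is cyclic. The corresponding part of $\hH_\SC$ is a product of blocks indexed by $W_F/W_K$. The first block is the group $\sH$ attached to $(\sG_1,\tau^m)$, mapped to $\hG_\SC$ by $x\mapsto x\,\tau(x)\cdots\tau^{m-1}(x)$.

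If $J\subset W_E$, the two contributions are equal by (i) and (ii). Suppose that $J\not\subset W_E$. Then the contribution to $c_{\xi\circ\phi}$ is trivial. The contribution $c'$ to $c_\phi$ is trivial too, unless $J\subset W_K$. If $c'\neq1$, its components in the blocks generate a module induced from the trivial $W_K$-module $\Z/p$. By \eqref{cyclic} and Shapiro's lemma, $w\mapsto c'^{\,v(w)}$ is a coboundary in this module. So this contribution is removed by conjugating with an element of the module. Such an element commutes with $\phi(\SL_2)$ and with the other contributions. This proves the claim, and all the axioms for $\alpha\circ\LL$ follow.

If $\theta=1$, then $m=1$ and $E=K$, so $\xi\circ\alpha(\phi)=\alpha(\xi\circ\phi)$ exactly. As $\alpha$ preserves centralizers, it transports a refinement to a refinement.
\end{proof}

We need one more construction. Let $k=\mathbb F_p(\mu_d)$, a field with $256$ or $27$ elements. Identify $\Delta=\mathrm{Gal}(\Q_p(\mu_d,p^{1/d})/\Q_p)$ with the group of maps $x\mapsto\zeta x^{p^i}$ of $k$, where $\zeta\in\mu_d$. Let $B$ be an irreducible $\mathbb F_p[\Delta]$-module on which $\mu_d$ acts non-trivially. Then $H^1(\Delta,B)=0$. Local duality gives $H^2(\Q_p,B)=0$, and the Euler characteristic formula gives $H^1(\Q_p,B)\neq0$. A nonzero class lifts $W_{\Q_p}\to\Delta$ to a surjection
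\begin{equation}\label{surj}
W_{\Q_p}\longrightarrow B\rtimes\Delta .
\end{equation}
The image of $J$ is the normal closure $B\rtimes\mu_d$ of $\mu_d$.

\subsection{The case $p=2$}

Take $B=k$ in \eqref{surj}. Let $V_0$ have an orthonormal basis $(e_\zeta)_{\zeta\in\mu_{17}}$. We let $\Delta$ permute this basis, and we let $a\in k$ multiply $e_\zeta$ by $(-1)^{\mathrm{Tr}(a/\zeta)}$. This gives $\phi_0:W_{\Q_2}\to\mathrm O(V_0)$. The $17$ characters of $k$ are distinct and are permuted transitively by $\mu_{17}$. So $V_0$ is irreducible under $J$.

Call $\sG$ \emph{large orthogonal} if $\sG=\mathrm{Spin}(V)$ with $\dim V\geq17$. Let $\kappa$ generate the kernel of $\sG\to\mathrm{SO}(V)$. An action of $J$ is a map $J\to\mathrm{PO}(V)$. It lifts to $\mathrm O(V)$ because $J$ has cohomological dimension at most $1$, and the lift is unique because $J$ has no quotient of order $2$. Let $n(V)$ be the multiplicity of $V_0|_J$ in $V$. Put $c(\sG)=\kappa^{n(V)}$, and put $c(\sG)=1$ for all other simple groups.

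This is a rule. Property (i) holds because $V_0$ is a representation of $W_{\Q_2}$. For (ii), suppose first that $\sG$ is not large orthogonal. Then $\sH$ can have a large orthogonal factor only if $\sG=\SL_N$ and $\tau$ is outer, and in that case $\kappa$ maps to $1$.

Suppose next that $\sG=\mathrm{Spin}(V)$ is large orthogonal, with $\tau$ given by $t\in\mathrm O(V)$. Then $J$ commutes with $t$. We have a $J$-stable decomposition $V=V_+\oplus V_-\oplus U\oplus U^\vee$, where $V_\pm$ are the $\pm1$-eigenspaces of $t$. Apart from factors of type $A$, the group $\sH$ consists of the groups $\mathrm{Spin}(V_\pm)$. Their elements $\kappa$ map to $\kappa$. Since $V_0$ is self-dual, $n(V)\equiv n(V_+)+n(V_-)\pmod2$. Since $n(V_\pm)=0$ when $\dim V_\pm<17$, property (ii) follows.

By \cite{Lab}, $\phi_0\otimes\det\phi_0$ lifts to a parameter $\phi:W_{\Q_2}\to\mathrm{GSpin}_{17}(\C)$ of $\mathrm{GSp}_{16}$. It is primitive by Schur's lemma, and $\alpha(\phi)$ is its twist by the unramified quadratic character. So $\alpha(\phi)\not\sim\phi$, by Step 2 of Proposition \ref{rigid}. As $\Pi_\phi\neq\emptyset$, the correspondence $\LL'=\alpha\circ\LL$ differs from $\LL$. The two agree on $\GL_n$, where $c_\phi=1$.

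We now prove the last assertion of Theorem \ref{sharp}. First we claim that if $v(w)$ is odd, then $\phi_0(w)$ has both $1$ and $-1$ as eigenvalues. After conjugation, $w$ maps to $(a,\sigma)$ with $\sigma$ a generator of $\mathrm{Gal}(k/\mathbb F_2)$. This $\sigma$ has two orbits $O$ of length $8$ on $\mu_{17}\setminus\{1\}$. The two sums $\sum_{\zeta\in O}\zeta^{-1}$ lie in $\mathbb F_2$ and add up to $1$, so one of them is $0$. On that orbit the product of the signs is $1$. Hence every eighth root of unity is an eigenvalue, which proves the claim.

Now let $\phi$ be any semisimple parameter of any $G$, and let $v(w)$ be odd. Write $w(\cdot)$ for conjugation by $\phi(w)$. The element $c_\phi$ comes from $\prod\kappa_i$, the product over the $J$-stable large orthogonal factors with $n(V_i)$ odd. Let $\sG_1,\dots,\sG_m$ be a cycle of these factors under $w$. It suffices to find $y\in\prod_i\sG_i$ with $y^{-1}w(y)=\kappa_1\cdots\kappa_m$. The product of these $y$ over all cycles then conjugates $\phi(w)$ to $c_\phi\phi(w)$.

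If $m$ is even, take $y=\kappa_1\kappa_3\cdots\kappa_{m-1}$. If $m$ is odd, let $w^m$ act on $\sG_1$ through $g\in\mathrm O(V_1)$. On the isotypic part $V_0\otimes U$ we have $g=\phi_0(w^m)\otimes h$, where $h$ is orthogonal and $\dim U$ is odd. So $h$ has an eigenvalue $\pm1$. By the claim, the semisimple element $g$ has unit eigenvectors $x_+,x_-$ with eigenvalues $1,-1$. Their Clifford product $x\in\sG_1$ satisfies $w^m(x)=\kappa_1x$. We take
\[
y=x\,w(x)\cdots w^{m-1}(x)\cdot\kappa_2\kappa_4\cdots\kappa_{m-1}.
\]

Consequently $r\circ\LL'(\pi)^\sss\cong r\circ\LL(\pi)^\sss$ for every algebraic representation $r$ of any $\hG\rtimes W_E$. So $\LL$ and $\LL'$ have the same $\gamma$-factors and satisfy the same Scholze--Shin equations. That spin groups admit element-conjugate homomorphisms which are not conjugate goes back to Larsen \cite{Lar}.

\subsection{The case $p=3$}

Let $\sE$ be the simply connected complex group of type $E_6$, and let $z_0$ generate its center. Let $F_4\subset\sE$ be the fixed group of the pinned involution $\vartheta$. We use the following facts about the Jordan subgroup \cite{Ale,CLSS}. There is a subgroup $A\cong(\Z/3)^3$ of $F_4$ whose normalizer in $F_4$ is $A\rtimes\SL_3(\mathbb F_3)$. Its centralizer $Q$ in $\sE_\ad$ has order $3^6$, and $A$ is the center, the commutator subgroup and the Frattini subgroup of $Q$.

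The group $\SL_3(\mathbb F_3)$ is transitive on the $26$ non-trivial characters of $A$. So the $27$-dimensional representation of $\sE$ restricts to the regular representation of $A$, and the centralizer of $A$ in $\sE$ is abelian. As $Q$ is not abelian, the commutator map $Q/A\to\Hom(A,Z(\sE))$ is nonzero. By equivariance it is an isomorphism.

View $\Delta$ as a subgroup of $\SL_3(\mathbb F_3)$, and take $B=Q/A$ in \eqref{surj}. Since $H^2(\Q_3,A)=0$, this map lifts to $\phi_0:W_{\Q_3}\to Q\rtimes\Delta\subset\sE_\ad$. The lift is onto because $A$ is the Frattini subgroup of $Q$. We have $\phi_0(J)=Q\rtimes\mu_{13}$ and $\phi_0([J,J])=Q$.

The centralizer of $\phi_0(J)$ in $\Aut(\sE)$ is trivial. Indeed, the centralizer of $A$ is $Q\rtimes\langle\vartheta\rangle$. The involution $\vartheta$ inverts $Z(\sE)$, and hence inverts $Q/A$. So the centralizer of $Q$ is $A$, and $A^{\mu_{13}}=1$.

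Let $\sG$ be of type $E_6$, $E_7$ or $E_8$, with an action of $J$. A \emph{marking} of $\sG$ is a non-trivial $J$-equivariant homomorphism $\nu:\sE\to\sG$, where $J$ acts on $\sE$ through $\phi_0$.

\begin{lem}
The group $\sG$ has at most one marking.
\end{lem}
\begin{proof}
Let $M=\nu(\sE)$. By \cite{Dyn}, $M$ is conjugate to the derived group of the standard Levi subgroup of type $E_6$. So $\nu$ is injective, and $C=Z_\sG(M)^\circ$ is $1$, $\C^\times$ or $\SL_3$. As an $M$-module, $\Lie\,\sG$ is the sum of $\Lie\,M$, $\Lie\,C$ and copies of the two $27$-dimensional representations.

The image of $MC$ has index $2$ in the stabilizer of $M$ in $\Aut(\sG)$. So $J$ acts through $MC$. Its image in $C_\ad$ is a finite solvable subgroup of $\mathrm{PGL}_3$ generated by $13$-elements. By It\^o's theorem \cite[Theorem 14.6]{Isa}, applied to its preimage in $\SL_3$, it is a $13$-group, and hence abelian.

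Therefore $[J,J]$ acts through a subgroup of $M$ which maps onto $Q$. This subgroup contains $Z(M)$, because the commutator map above is nonzero. It has no invariants in $\Lie\,M$ or in the $27$-dimensional representations. So $\Lie\,C=(\Lie\,\sG)^{[J,J]}$. Thus the action of $J$ determines $C$, and with it $M$, which is the derived group of $Z_\sG(C)^\circ$. It also determines $\nu$, since $\phi_0(J)$ has trivial centralizer in $\Aut(\sE)$.
\end{proof}

Put $c(\sG)=\nu(z_0)$ if $\sG$ has a marking $\nu$, and $c(\sG)=1$ for all other simple groups. This is a rule. In (i), if $\nu$ is a marking of $\sG$, then $f\circ\nu\circ\phi_0(w)^{-1}$ is a marking of $\sG'$, and $\phi_0(w)$ fixes $z_0$.

In (ii), the group $\sH$ has at most one factor of type $E$, and it has one only if $\sG$ is of type $E$. A marking of this factor gives a marking of $\sG$. Conversely, a marking $\nu$ of $\sG$ satisfies $\tau\circ\nu=\nu$ by uniqueness, so it lifts to $\sH$. It lands in a factor of type $E$, because $\sE$ has no non-trivial homomorphism to a simple group of another type and of rank at most $8$.

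Finally, lift $\phi_0$ to a parameter $\phi$ of $\GE$ over $\Q_3$ \cite{Lab}. It is primitive and $c_\phi=z_0$. So $\alpha(\phi)$ is the twist of $\phi$ by an unramified character of order $3$, and $\alpha(\phi)\not\sim\phi$ as before. By Lemma \ref{modify}, $\LL'=\alpha\circ\LL$ has the required properties. This completes the proof of Theorem \ref{sharp}. \qed

\begin{thebibliography}{DHKZ}
\bibitem[Ale]{Ale} A.~V. Alekseevskii, \emph{Finite commutative Jordan subgroups of complex simple Lie groups}, Funct. Anal. Appl. 8 (1974).
\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[BMY]{BMY} A. Bertoloni Meli and A. Youcis, \emph{An approach to the characterization of the local Langlands correspondence}, arXiv:2003.11484.
\bibitem[Bor]{Bor} A. Borel, \emph{Automorphic $L$-functions}, Proc. Sympos. Pure Math. 33, part 2, 1979.
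\bibitem[CLSS]{CLSS} A.~M. Cohen, M.~W. Liebeck, J. Saxl and G.~M. Seitz, \emph{The local maximal subgroups of exceptional groups of Lie type, finite and algebraic}, Proc. London Math. Soc. 64 (1992).
\bibitem[CF]{CF} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I: Kaletha's parametrization}, arXiv:2609.16381.
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Dyn]{Dyn} E.~B. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik 30 (1952).
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha and L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem[Gri]{Gri} R.~L. Griess, \emph{Elementary abelian $p$-subgroups of algebraic groups}, Geom. Dedicata 39 (1991).
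\bibitem[Hai]{Hai} T. Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, in Automorphic forms and Galois representations, vol.~2, Cambridge, 2014.
\bibitem[Han]{Han} D. Hansen, \emph{Excursion operators and the stable Bernstein center}, preprint, 2026.
\bibitem[Har]{Har} M. Harris, \emph{Local Langlands correspondences}, arXiv:2205.03848.
\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.
\bibitem[Hen93]{Hen93} G. Henniart, \emph{Caract\'erisation de la correspondance de Langlands locale par les facteurs $\epsilon$ de paires}, Invent. Math. 113 (1993).
\bibitem[Hen00]{Hen00} G. Henniart, \emph{Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique}, Invent. Math. 139 (2000).
\bibitem[Isa]{Isa} I.~M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.
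\bibitem[Kal16]{Kal16} T. Kaletha, \emph{The local Langlands conjectures for non-quasi-split groups}, in Families of automorphic forms and the trace formula, Springer, 2016.
\bibitem[Kal22]{Kal22} T. Kaletha, \emph{On the local Langlands conjectures for disconnected groups}, arXiv:2210.02519.
\bibitem[KS99]{KS} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).
\bibitem[KS12]{KS12} R. Kottwitz and D. Shelstad, \emph{On splitting invariants and sign conventions in endoscopic transfer}, arXiv:1201.5658.
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Cohomologie, $L$-groupes et fonctorialit\'e}, Compositio Math. 55 (1985).
\bibitem[Lar]{Lar} M. Larsen, \emph{On the conjugacy of element-conjugate homomorphisms}, Israel J. Math. 88 (1994).
\bibitem[Mok]{Mok} C.~P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
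\bibitem[Ng\^o]{Ngo} B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Sch]{Sch} P. Scholze, \emph{The local Langlands correspondence for $\GL_n$ over $p$-adic fields}, Invent. Math. 192 (2013).
\bibitem[SS]{SS} P. Scholze and S.~W. Shin, \emph{On the cohomology of compact unitary group Shimura varieties at ramified split places}, J. Amer. Math. Soc. 26 (2013).
\bibitem[Ste]{Ste} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\bibitem[Tad]{Tad} M. Tadi\'c, \emph{Notes on representations of non-archimedean $\SL(n)$}, Pacific J. Math. 152 (1992).
\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 194 (2008).
\bibitem[Xu16]{Xu16} B. Xu, \emph{On a lifting problem of $L$-packets}, Compositio Math. 152 (2016).
\bibitem[Xu18]{Xu18} B. Xu, \emph{$L$-packets of quasisplit $\mathrm{GSp}(2n)$ and $\mathrm{GO}(2n)$}, Math. Ann. 370 (2018).
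\end{thebibliography}

\end{document}
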